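\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Fil}{\mathrm{Fil}}

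\title[Periodic minimal surfaces with prescribed Scherk ends]{Finiteness of periodic minimal surfaces with prescribed Scherk ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, up to translation, there are only finitely many embedded singly periodic minimal surfaces of given period and genus whose Scherk ends point in given directions. Their number is bounded in terms of the genus and the number of ends. We also prove that an embedded doubly periodic minimal surface of finite topology is isolated, up to translation, among those with the same lattice and the same periods and directions of the ends. As a consequence, in every genus, the moduli spaces of these surfaces have at most the expected dimension. No symmetry or nondegeneracy is assumed.

The proofs rely on functional transcendence, on o-minimality, and on positivity on the moduli space of stable curves.
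\end{abstract}

\maketitle

\section{Introduction}

This paper is about the number of embedded periodic minimal surfaces in $\RR^3$ with prescribed behavior at infinity. The main result concerns surfaces invariant under one translation. The terminology is recalled just below.

\begin{thmx}\label{thmA}
For all $g$ and $r$ there is a number $C(g,r)$ with the following property. Let $\Lambda\subset\RR^3$ be a lattice of rank one and let $u_1,\dots,u_r$ be unit vectors, not necessarily distinct. Up to translation, $\RR^3/\Lambda$ contains at most $C(g,r)$ Scherk-type surfaces of genus $g$ with $r$ ends whose directions are $u_1,\dots,u_r$.
\end{thmx}

For a lattice $\Lambda\subset\RR^3$ of rank one or two, a \emph{Scherk-type surface} in $\RR^3/\Lambda$ is a connected, oriented, non-flat, properly embedded minimal surface of finite topology, each end of which is asymptotic to a flat half-cylinder. The \emph{period} of an end is the element of $\Lambda$ given by a loop around it. Its \emph{direction} is the outward unit vector along the half-cylinder, orthogonal to the period. The positions of the half-cylinders are not prescribed in Theorem \ref{thmA}. Orientability can always be arranged by passing to a sublattice of index two.

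When $\Lambda$ has rank two, we take it to be horizontal. The condition on the ends then follows from the other conditions \cite{MR89}. There is a unit vector $u$ such that all top ends have direction $u$ and all bottom ends have direction $-u$. If $N$ is the unit normal of such a surface $M$, the integral
$$\cA(M)=\int_M (N\cdot u)^2\,dA$$
is finite. It plays the role of a renormalized area.

\begin{thmx}\label{thmB}
Fix a lattice $\Lambda$ of rank two, a genus, and the periods and directions of the ends. Up to translation, every Scherk-type surface in $\RR^3/\Lambda$ with these data is isolated among such surfaces, and for each $A$ only finitely many of them satisfy $\cA(M)\le A$.
\end{thmx}

The period problem for these surfaces is a system of real analytic equations. Once the data above are fixed, it has as many equations as unknowns, and this count gives the expected dimension of the moduli space. The implicit function theorem confirms the count at a nondegenerate surface. It gives no such control on a component made entirely of degenerate surfaces, and to our knowledge it was not known whether such a component can have larger dimension. It cannot.

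\begin{corx}\label{corC}
In any genus, a smooth family of pairwise non-similar Scherk-type surfaces depends on at most
\begin{enumerate}
\item $r-3$ parameters, if they are singly periodic with $r$ ends;
\item three parameters, if they are doubly periodic with parallel top and bottom ends;
\item one parameter, if they are doubly periodic with non-parallel top and bottom ends.
\end{enumerate}
\end{corx}

All three bounds are attained, respectively by Karcher's saddle towers \cite{Ka}, the Karcher--Meeks--Rosenberg tori (see \cite{PRT}), and Scherk's doubly periodic surfaces.

The central step is the following statement, in which embeddedness plays no part. Its precise form is Theorem \ref{flux}.

\begin{thmx}\label{thmD}
Along a real analytic family of immersed minimal surfaces in $\RR^3/\Lambda$ with Scherk ends of fixed periods and directions, the flux of every closed curve is constant.
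\end{thmx}

It follows that the solutions of the real period problem form a \emph{complex} analytic set. We show that the embedded solutions form an algebraic set, and then that this set contains no curve.

\begin{rem}
We do not prove that Scherk-type surfaces are nondegenerate, and we do not compute $C(g,r)$. We leave open whether the bound on $\cA$ is needed for finiteness in Theorem \ref{thmB}. It is not needed for Corollary \ref{corC}. The method requires the Weierstrass forms to have simple poles, so it does not cover planar, catenoidal or helicoidal ends.
\end{rem}

\subsection{Relation to earlier work}
Meeks and Rosenberg \cite{MR89,MR93} developed the general theory of periodic minimal surfaces. Examples of high genus are plentiful. See \cite{Tr,Ch,CCL} for the singly periodic case and \cite{CW,WW} for the doubly periodic case. The families obtained by gluing in \cite{Ch,CCL,CW} have the expected number of parameters.

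\subsubsection*{Work of P\'erez and Ros, and of Hauswirth and Traizet}
P\'erez and Ros \cite{PR} studied the moduli space of embedded minimal surfaces of finite total curvature in $\RR^3$ near its nondegenerate points. Hauswirth and Traizet \cite{HT} did the same for doubly periodic surfaces and found a manifold of dimension three or one. Parts (2) and (3) of Corollary \ref{corC} give these dimensions as upper bounds without the nondegeneracy hypothesis.

\subsubsection*{Classification in low complexity}
Complete classifications are due to P\'erez and Traizet \cite{PT} for singly periodic surfaces of genus zero, and to Meeks and Wolf \cite{MW} for singly periodic surfaces with four ends. In the doubly periodic case they are due to Lazard-Holly and Meeks \cite{LM} in genus zero, and to P\'erez, Rodr\'iguez and Traizet \cite{PRT} in genus one with parallel ends. In their ranges these results are more precise than ours.

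\subsubsection*{Work of Meeks, P\'erez and Ros}
In \cite{MPR}, and later in \cite{PRT,PT}, one prescribes fluxes as well as periods in order to obtain a complex analytic set, and one bounds the curvature by a blow-up argument which uses the flux. Lemmas \ref{openclosed} and \ref{curvature} below follow this approach. What makes it available here is that, by Theorem \ref{thmD}, the fluxes need not be prescribed.

\subsubsection*{Functional transcendence}
The proof of Theorem \ref{thmD} uses the Ax--Schanuel theorem for principal connections of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. Ax's theorem for the exponential function has recently been used to exclude curves of critical points in a quite different setting, that of Gaussian mixtures. See \cite{AR} and the work of Wang cited there.

\subsection{Organization of the paper}
Section \ref{secW} describes an algebraic variety of Weierstrass data and two of its basic properties. Theorem \ref{thmD} is proved in Section \ref{secflux}. In Section \ref{secalg} we bound the periods near stable curves and deduce that the embedded solutions form an algebraic set. Section \ref{secfin} shows that this set is finite and completes the proofs of Theorems \ref{thmA} and \ref{thmB} and of Corollary \ref{corC}.

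\section{The variety of Weierstrass data}\label{secW}

We fix notation in this section. The dot product on $\RR^3$ is extended $\CC$-bilinearly to $\CC^3$. In rank one we take $\Lambda=\ZZ e_3$, and in rank two $\Lambda$ is horizontal.

\subsection{Periods and fluxes}\label{ends}
Let $x\colon M\to\RR^3/\Lambda$ be a Scherk-type surface. By \cite{MR89,MR93}, $M$ is conformally $X\setminus\{p_1,\dots,p_r\}$ with $X$ compact, and $\Phi=2\partial x$ is a $\CC^3$-valued holomorphic one-form on $M$ with a simple pole at each $p_j$. It has no zeros, $\Phi\cdot\Phi=0$, and $x=\re\int\Phi$. For a closed curve $\gamma$ we write
$$\int_\gamma\Phi=T(\gamma)+iF(\gamma).$$
Here $T(\gamma)\in\Lambda$ is the period and $F(\gamma)\in\RR^3$ is the flux, that is, the integral of the unit conormal.

Put $\rho_j=-2\pi i\operatorname{Res}_{p_j}\Phi=T_j+iF_j$ and $\rho=(\rho_1,\dots,\rho_r)$. Then $\sum\rho_j=0$ and $\rho_j\cdot\rho_j=0$, so $T_j$ and $F_j$ are orthogonal and of equal length. In a local coordinate $z$ at $p_j$,
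\begin{equation}\label{eq:end}
x=b_j-\frac1{2\pi}\big(F_j\log|z|+T_j\arg z\big)+O(|z|)
\end{equation}
for a constant $b_j$. The end has period $T_j$ and direction $F_j/|F_j|$. Thus fixing the periods and directions of the ends is the same as fixing $\rho$.

Since the end is embedded, $T_j$ is primitive in $\Lambda$. In rank one this means $T_j=\pm e_3$, so a list of directions corresponds to at most $2^r$ values of $\rho$. In rank two the $n^+$ top ends are parallel to each other, and so are the $n^-$ bottom ends \cite{MR89}. Their periods are therefore $\pm T^+$ and $\pm T^-$, and their fluxes $F^+$ and $F^-$ satisfy
\begin{equation}\label{eq:balance}
n^+F^++n^-F^-=0.
\end{equation}
Hence every $F_j$ is a multiple of $u=F^+/|F^+|$, which is not horizontal. The upward flux through any regular level set of $x_3$ is $n^+F^+$.

\subsection{The parameter space}
Let $L=K_X(p_1+\dots+p_r)$ and let $Q\subset\mathbb P^2$ be the conic $q\cdot q=0$. The form $\Phi$ is a nowhere vanishing section of $L^{\oplus3}$. The Gauss map is $\cG=[\Phi]\colon X\to Q$, and $\cG^*\mathcal O(1)=L$. Since $M$ is not flat, $2g-2+r>0$. The total curvature is $-2\pi(2g-2+r)$.

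Choose a family of stable $r$-pointed curves of genus $g$ over a projective variety $\overline B$ whose moduli map $\overline B\to\overline M_{g,r}$ is finite and surjective \cite[Chapter XII]{ACG}. We also write $L$ for the relative dualizing sheaf twisted by the marked points. Let $E\to\overline B$ be the vector bundle whose fiber at $b$ is $H^0(X_b,L)^{\oplus3}$.

\begin{defn}
Let $\cW\subset E$ be the set of pairs $(b,\Phi)$ such that $X_b$ is smooth, $\Phi\cdot\Phi=0$, and $\Phi$ vanishes nowhere as a section of $L^{\oplus 3}$. We consider the subsets
$$\Sigma_\rho\subset\cS_\rho\subset\cW_\rho\subset\cW.$$
On $\cW_\rho$ the residues are given by $\rho$. On $\cS_\rho$, in addition, $T(\gamma)\in\Lambda$ for every closed curve $\gamma$. On $\Sigma_\rho$, in addition, the immersion $x=\re\int\Phi$ into $\RR^3/\Lambda$ is an embedding.
\end{defn}

Both $\cW$ and $\cW_\rho$ are quasi-projective varieties, possibly singular and reducible. The set $\cS_\rho$ is closed and real analytic in $\cW_\rho$, and the periods $T(\gamma)$ are locally constant on it. Every Scherk-type surface with data $g,\rho$ comes from a point of $\Sigma_\rho$, and that point determines it up to translation.

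Whenever we differentiate or take limits in $\cW_\rho$, we choose holomorphic fiber coordinates $z$ at the marked points and a local smooth trivialization of the family which preserves them. The polar parts of $\Phi$ are then fixed, so differences and derivatives of $\Phi$ are smooth closed forms on the compact surface $X$.

\begin{lem}\label{openclosed}
The set $\Sigma_\rho$ is open and closed in $\cS_\rho$.
\end{lem}

\begin{proof}
Consider a convergent sequence in $\cS_\rho$, with immersions $x_n$ and limit $x$. For large $n$ the periods of $x_n$ and $x$ agree. After translations, $x_n-x$ is then a smooth map $X\to\RR^3$ which tends to zero with all its derivatives.

Suppose that $x$ is an embedding. Disjoint representatives of two of its ends are at positive distance, by the maximum principle at infinity \cite{MR90}. Together with \eqref{eq:end}, this shows that $x(M)$ has a tubular neighborhood of constant radius. So $x_n$ is an embedding for large $n$.

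Suppose instead that the $x_n$ are embeddings. Let $\tilde x_n,\tilde x\colon\widetilde M\to\RR^3$ be the pullbacks under $\RR^3\to\RR^3/\Lambda$. The surface $\widetilde M$ is connected, since disjoint properly immersed minimal surfaces in $\RR^3$ are planes \cite{HM}. Two distinct germs of minimal surfaces through one point meet transversally somewhere nearby, and a transverse self-intersection of $\tilde x$ would persist for $\tilde x_n$. Hence $\tilde x$ is a finite covering of a properly embedded surface $S\subset\RR^3$, which is two-sided. Along any given loop in $S$, for large $n$, the sheets of this covering are ordered by the signed distance of $\tilde x_n$ from $S$. The covering therefore has trivial monodromy. As $\widetilde M$ is connected, it has degree one.
\end{proof}

\subsection{The period map}
Locally on $\cW_\rho$ we have the holomorphic map
$$\Pi=[\Phi]\in H^1(M,\CC^3).$$
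Its derivatives lie in the subspace $H^1(X,\CC^3)$, on which we use the alternating form
$$\langle\alpha,\beta\rangle=\sum_{k=1}^3\int_X\alpha_k\wedge\beta_k .$$
The next lemma is a version, for punctured surfaces, of the Lagrangian property of periods of compact minimal surfaces in flat tori; see \cite{Ej}.

\begin{lem}\label{isotropy}
Let $Z\to\cW_\rho$ be a holomorphic map from a complex manifold. Then $\langle\partial_v\Pi,\partial_{v'}\Pi\rangle=0$ for any two tangent vectors $v,v'$ at a point of $Z$.
\end{lem}

\begin{proof}
As $\Pi$ is holomorphic, we may regard $v$ and $v'$ as real tangent vectors. Locally on $M$ write $\Phi=q\,\sigma$, with $\sigma$ a scalar one-form and $q$ a $\CC^3$-valued function satisfying $q\cdot q=0$. Both depend smoothly on the parameters, and we denote their derivatives by subscripts. Then $q\cdot q_v=q\cdot q_{v'}=0$, so
\begin{multline*}
\sum_k\partial_v\Phi_k\wedge\partial_{v'}\Phi_k
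=(q_v\cdot q_{v'})\,\sigma\wedge\sigma+(q_v\cdot q)\,\sigma\wedge\sigma_{v'}\\
+(q\cdot q_{v'})\,\sigma_v\wedge\sigma+(q\cdot q)\,\sigma_v\wedge\sigma_{v'}=0 .
\end{multline*}
Integrating over $X$ gives the result.
\end{proof}

\section{Constancy of the flux and Ax--Schanuel}\label{secflux}

\begin{thm}[\bf Theorem \ref{thmD}]\label{flux}
The map $\Pi$ is constant along every real analytic arc in $\cW_\rho$ on which $\re\Pi$ is constant. In particular it is constant along every real analytic arc in $\cS_\rho$.
\end{thm}

We first recall the transcendence result that we need. Following \cite{BCFN}, a complex algebraic group $G$ with Lie algebra $\fg$ is \emph{sparse} if no proper Lie subalgebra of $\fg$ has algebraic hull $\fg$.

\begin{fact}[{\cite[Theorem A]{BCFN}}]\label{AS}
Let $G$ be sparse. Let $P\to Z$ be a principal $G$-bundle over a smooth irreducible variety, with a flat algebraic principal connection whose horizontal leaves are Zariski dense. Let $V\subset P$ be an irreducible subvariety, and let $U$ be an irreducible analytic germ contained in $V$ and in one leaf. If $\dim V<\dim U+\dim G$, then the image of $U$ is not Zariski dense in $Z$.
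\end{fact}

We use it in the following infinitesimal form, which is also how it is proved in \cite{BCFN}. Let $\Omega\colon TP\to\fg$ be the connection form. Its kernel is the tangent space to the leaves.

\begin{lem}\label{onto}
In the setting of Fact \ref{AS}, consider a holomorphic map from a disc to a leaf whose image in $Z$ is Zariski dense. Let $V\subset P$ be the Zariski closure of its image. Outside a discrete subset of the disc, the image point $p$ is a smooth point of $V$ and $\Omega(T_pV)=\fg$.
\end{lem}

\begin{proof}
Let $V^\circ$ be the dense Zariski open set of smooth points of $V$ at which $\Omega|_V$ has maximal rank $k$. Its preimage in the disc has discrete complement. The kernel of $\Omega$ defines a foliation of $V^\circ$ of dimension $\dim V-k$. A local leaf $U$ of this foliation through a point of our curve contains a germ of the curve, so its image in $Z$ is Zariski dense. Fact \ref{AS} gives $k\geq\dim G$.
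\end{proof}

\subsection{Monodromy and the Hodge filtration}
Let $Z$ be a smooth irreducible quasi-projective variety. Let $\cH$ be a finite direct sum of variations of mixed Hodge structure of the form $H^1(X_z\setminus\{p_1,\dots,p_r\})$, for algebraic families of pointed smooth curves over $Z$. Let $G\subset{\rm GL}(\cH_z)$ be the Zariski closure of the monodromy group, and assume that $G$ is connected.

Deligne's splitting identifies a mixed Hodge structure with the graded space of its Hodge filtration $\Fil$. The identification is compatible with morphisms, duals and tensor products. For $v\in T_zZ$, the graded map of the Gauss--Manin derivative $\nabla_v$ thus becomes an endomorphism $\theta(v)$ of $\cH_z$. On one summand we have
$$H^1(M,\CC)=\Fil^1\oplus H^{0,1}(X),\qquad \Fil^1=H^0(X,L).$$
The map $\theta(v)$ vanishes on $H^{0,1}(X)$. It sends a form in $\Fil^1$ to the $H^{0,1}(X)$-component of the derivative along $v$ of any local section of $\Fil^1$ extending that form.

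The following is a standard consequence of the theorem of the fixed part; compare \cite{An}.

\begin{lem}\label{hodge}
The group $G$ is sparse, and $\theta(v)\in\fg$ for every $v\in T_zZ$.
\end{lem}

\begin{proof}
The action of $G$ on the weight graded space of $\cH_z$ has unipotent kernel, and its image is semisimple by \cite[4.2.9]{De71}. So $G$ has no nontrivial characters, and $G/[G,G]$ is a vector group. Let $\mathfrak h\subset\fg$ be a Lie subalgebra with algebraic hull $\fg$. A Lie algebra and its algebraic hull have the same derived algebra, so $\mathfrak h\supset[\fg,\fg]$. Every subspace of the Lie algebra of a vector group is algebraic. Hence $\mathfrak h$ is algebraic, and $\mathfrak h=\fg$.

By Chevalley's theorem, $G$ is the stabilizer in ${\rm GL}(\cH_z)$ of a line $\CC s$ in a finite sum of tensor products of $\cH_z$ and its dual. Having no characters, $G$ fixes $s$. The theorem of the fixed part \cite[4.19]{SZ} (see also \cite{An}) states that the monodromy invariants of an admissible variation form a constant subvariation. It applies to these tensor constructions, since variations of geometric origin are admissible. On a constant variation the graded map of $\nabla_v$ is zero. By the compatibilities above, $\theta(v)s=0$, where $\theta(v)$ acts as a derivation. Thus $\theta(v)$ lies in the Lie algebra of the stabilizer of $\CC s$.
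\end{proof}

\subsection{Proof of Theorem \ref{flux}}
Let $\gamma(t)$ be a nonconstant real analytic arc on which $\re\Pi$ is constant. By analyticity it suffices to prove that $d\Pi/dt=0$ on some subinterval.

Extend $\gamma$ holomorphically to complex $t$. Let $\cW_\rho^c$ be the complex conjugate variety. It parametrizes the same punctured surfaces with the opposite complex structure, together with the forms $\overline\Phi$. The map
$$\Gamma(t)=\big(\gamma(t),\overline{\gamma(\bar t)}\big)\in\cW_\rho\times\cW_\rho^c$$
is holomorphic. Let $Z$ be the smooth locus of the Zariski closure of its image. The two families of punctured curves give a variation $\cH=\cH_1\oplus\cH_2$ on $Z$. Replace $Z$ by a connected finite \'etale cover so that the group $G$ is connected. After restricting to a small disc centered at a suitable real point, $\Gamma$ lifts to $Z$, and its image is still Zariski dense.

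Near this disc, parallel transport identifies the fibers of both $\cH_1$ and $\cH_2$ with $H=H^1(M,\CC)$, where $M$ is the underlying smooth surface. The Weierstrass forms of the two families are algebraic sections of the de Rham bundles $\cH_1\otimes\CC^3$ and $\cH_2\otimes\CC^3$. They give local holomorphic maps $\Pi_1,\Pi_2$ from $Z$ to $H\otimes\CC^3$. For real $t$ we have $\Pi_2=\overline{\Pi_1}$ at $\Gamma(t)$. Therefore $\Pi_1+\Pi_2$ is constant along $\Gamma$, first for real $t$ and then for all $t$.

Consider the bundle of isomorphisms $\cH_z\to H\oplus H$, and let $P$ be the Zariski closure of the horizontal leaf given by our identification. The Gauss--Manin connection has regular singularities, so its differential Galois group is $G$ \cite{De70}. In other words, $P\to Z$ is a principal $G$-bundle with Zariski dense leaves. Applying a frame to the two Weierstrass forms and adding the two components defines an \emph{algebraic} map $\Psi\colon P\to H\otimes\CC^3$. In the flat local trivialization of $P$ it reads
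$$\Psi\big(z,(h_1,h_2)\big)=h_1\Pi_1(z)+h_2\Pi_2(z),\qquad (h_1,h_2)\in G.$$
It is constant on the horizontal curve $(\Gamma(t),1)$, hence on the Zariski closure $V$ of that curve.

By Lemmas \ref{onto} and \ref{hodge}, for all real $t$ outside a discrete set, every $\xi=(\xi_1,\xi_2)\in\fg$ is the vertical part of a tangent vector $(v,\xi)$ to $V$ at $(\Gamma(t),1)$. Fix such a $t$. Since $d\Psi(v,\xi)=0$,
\begin{equation}\label{eq:dPsi}
\partial_v\Pi_1+\partial_v\Pi_2+\xi_1\Pi_1+\xi_2\Pi_2=0.
\end{equation}
All four terms lie in $H^1(X,\CC^3)$, because the residues are constant and the monodromy preserves them. Let a dot denote the derivative along $\Gamma$, so that $\dot\Pi_1=-\dot\Pi_2$. Lemma \ref{isotropy}, applied to each of the two families, gives
$$\langle\dot\Pi_1,\partial_v\Pi_1\rangle=0,\qquad
\langle\dot\Pi_1,\partial_v\Pi_2\rangle=-\langle\dot\Pi_2,\partial_v\Pi_2\rangle=0.$$
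Pairing \eqref{eq:dPsi} with $\dot\Pi_1$, we obtain
\begin{equation}\label{eq:key}
\langle\dot\Pi_1,\ \xi_1\Pi_1+\xi_2\Pi_2\rangle=0\qquad\text{for all }(\xi_1,\xi_2)\in\fg.
\end{equation}

The class $\dot\Pi_1$ is purely imaginary. Write it as $\nu-\bar\nu$ with $\nu\in H^{0,1}(X)\otimes\CC^3$, where $X$ has the complex structure given by $\gamma(t)$. Then $\dot\Pi_2=\bar\nu-\nu$, and its $(0,1)$-component for the opposite complex structure is $\bar\nu$. By Lemma \ref{hodge} we may take $\xi=\theta(\dot\Gamma)$ in \eqref{eq:key}. For this choice $\xi_1\Pi_1=\nu$ and $\xi_2\Pi_2=\bar\nu$, so
$$0=\langle\nu-\bar\nu,\ \nu+\bar\nu\rangle=2\langle\nu,\bar\nu\rangle.$$
The Hermitian form $i\langle\nu,\bar\nu\rangle$ is definite on $H^{0,1}(X)\otimes\CC^3$. Hence $\nu=0$ and $\dot\Pi_1=0$. \qed

\subsection{First consequences}
From now on $\rho$ is the list of residues of some Scherk-type surface, so that it has the properties described in Subsection \ref{ends}.

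\begin{cor}\label{analytic}
The set $\cS_\rho$ is a closed complex analytic subset of $\cW_\rho$, and $\Pi$ is locally constant on it. In rank two, $\cA$ is also locally constant on it.
\end{cor}

\begin{proof}
A real analytic set is locally connected by piecewise analytic paths. So $\Pi$ is locally constant on $\cS_\rho$ by Theorem \ref{flux}. Near each of its points, $\cS_\rho$ therefore coincides with a fiber of the holomorphic map $\Pi$.

Now take an analytic arc in $\cS_\rho$, in rank two. Since $\Pi$ is constant, $\dot\Phi=d(\dot x+i\dot y)$ for smooth maps $\dot x,\dot y\colon X\to\RR^3$. Write $\Phi\cdot u=\alpha+i\beta$ with $\alpha,\beta$ real closed forms, and let $M_\varepsilon$ be the complement of the discs $|z|<\varepsilon$ at the punctures. As $(N\cdot u)^2=1-|\nabla(x\cdot u)|^2$,
$$\cA=\lim_{\varepsilon\to0}\Big(\Area(M_\varepsilon)-\int_{M_\varepsilon}\alpha\wedge\beta\Big).$$
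By the first variation formula, the derivative of the first term tends to $\sum_j\dot x(p_j)\cdot F_j$. By Stokes' theorem, the derivative of the second term tends to
$$\sum_j\Big((\dot x(p_j)\cdot u)(F_j\cdot u)-(\dot y(p_j)\cdot u)(T_j\cdot u)\Big).$$
Both limits are locally uniform along the arc. They are equal because $F_j\in\RR u$ and $T_j\cdot u=0$.
\end{proof}

\section{Algebraicity of the embedded locus}\label{secalg}

We fix $g$ and $r$ and treat the two ranks together. In rank one, let $\Sigma$ be the union of the sets $\Sigma_\rho$ over all $\rho$. In rank two, fix $\rho$ and $A$, and let $\Sigma$ be the part of $\Sigma_\rho$ on which $\cA\le A$.

\begin{prop}\label{algebraic}
For each $\rho$, the set $\Sigma\cap\cW_\rho$ is a closed algebraic subset of $\cW_\rho$. The number of its connected components is bounded independently of $\rho$.
\end{prop}

\subsection{Compactness}
\begin{lem}\label{compact}
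The set $\Sigma$ is relatively compact in $E$.
\end{lem}

\begin{proof}
Choose a continuous norm on the fibers of $E$, and suppose that $s_n=\|\Phi_n\|\to\infty$ along a sequence in $\Sigma$. We may assume that $\Phi_n/s_n$ converges to a nonzero section on a stable curve. Take a small disc, away from the nodes and marked points, on which the limit does not vanish. It gives discs $D_n\subset M_n$ of diameter $O(s_n)$ and area at least $cs_n^2$, with $c>0$. We reach a contradiction by showing that $\Area(D_n)=O(s_n)$.

In rank one, let $y=(x_1,x_2,0)$, and translate so that $|y|<R$ on $D_n$ with $R=O(s_n)$. The vector field $Y=y/\max(R,|y|)$ is the gradient of a convex function, so its divergence along $M_n$ is nonnegative. Where $|y|<R$ this divergence equals $(1+N_3^2)/R$. We have $|Y|\leq1$, and each end has cross-sections of length tending to $1$. The divergence theorem on the minimal surface $M_n$ gives $\Area(D_n)\le rR$.

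In rank two, the integral of $|\nabla x_3|$ over a regular level set of $x_3$ is the constant $n^+F^+_3$. By the coarea formula, $\int_{D_n}|\nabla x_3|^2=O(s_n)$. Also $\int_{D_n}(N\cdot u)^2\le A$. Since $u$ is not horizontal, the function
$$|\nabla x_3|^2+(N\cdot u)^2=1-N_3^2+(N\cdot u)^2$$
is bounded below by a positive constant. Hence $\Area(D_n)=O(s_n)$.
\end{proof}

\subsection{Periods near a stable curve}\label{necks}
We recall the local structure of a family of nodal curves \cite[Chapter X]{ACG}. Work over a small neighborhood of a point of $E$, and let $e$ run over the nodes of the central curve. Around $e$ the family contains a \emph{neck}
$$\{zw=t_e,\ |z|\leq1,\ |w|\leq1\},$$
where $t_e$ is a holomorphic function on the base. Outside the necks the family is smoothly trivial. On the neck,
\begin{equation}\label{eq:neckform}
\Phi=\Big(\frac{\rho_e}{2\pi i}+zf(z)+wh(w)\Big)\frac{dz}z ,
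\end{equation}
where $\rho_e=T_e+iF_e$ and the holomorphic functions $f,h$ depend holomorphically on the point of $E$. Thus $T_e$ and $F_e$ are the period and the flux of the core curve. Since $dz/z=-dw/w$, we have uniformly
\begin{equation}\label{eq:neck}
x=b_e+\frac1{2\pi}\big(F_e\log|z|+T_e\arg z\big)+O(|z|+|w|)
\end{equation}
for a constant $b_e$. On $\cW$, the constant term of the Laurent series of $\Phi\cdot\Phi/(dz/z)^2$ vanishes. This gives $\rho_e\cdot\rho_e=O(t_e)$, that is,
\begin{equation}\label{eq:null}
|T_e|^2-|F_e|^2=O(t_e),\qquad T_e\cdot F_e=O(t_e).
\end{equation}

Let us cross each neck from $z=1$ to $w=1$ along a path on which $\log z$ increases by the principal value $\operatorname{Log}t_e$. The homology of each smooth punctured fiber is generated by a fixed finite list of cycles, made of these crossings and of paths outside the necks. We include the core curves in the list. The integrals of $\Phi$ over these cycles will be called the \emph{basic integrals}. By \eqref{eq:neckform}, each has the form
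\begin{equation}\label{eq:basic}
h_0+\sum_e n_e\frac{\rho_e}{2\pi i}\operatorname{Log}t_e,\qquad n_e\in\ZZ,
\end{equation}
with $h_0$ holomorphic on the base. By a \emph{chart} we mean a compact semialgebraic neighborhood contained in an open set of $E$ on which this description holds.

\begin{lem}\label{bounded}
In each chart, the real parts of the basic integrals take finitely many values on $\Sigma$.
\end{lem}

\begin{proof}
The values lie in $\Lambda$. So it suffices to show that every sequence of points of $\Sigma$ in the chart has a subsequence along which they are bounded. We may assume that the sequence converges in $E$, and then that each $T_e\in\Lambda$ is constant. Put $\ell_e=-\log|t_e|$. The real part of \eqref{eq:basic} is
\begin{equation}\label{eq:realpart}
-\frac1{2\pi}\sum_en_e\ell_eF_e+O(1).
\end{equation}
Call a neck \emph{long} if $t_e\to0$ and $T_e\neq0$. For any other neck, $\ell_eF_e$ is bounded by \eqref{eq:null}, and the image of the neck has bounded diameter by \eqref{eq:neck}.

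In rank one, the period $T_e$ of a long neck is vertical. By \eqref{eq:null} the vertical component of $\ell_eF_e$ tends to zero. The vector \eqref{eq:realpart} is itself vertical, so it is bounded.

In rank two we claim that, for each long neck $e$, the vector $\ell_eF_e$ stays at bounded distance from the line $\RR u$. This suffices, because \eqref{eq:realpart} is horizontal and $u$ is not.

On the middle half of a long neck the area tends to infinity, and the tangent planes converge uniformly to the plane spanned by $T_e$ and $\lim F_e$. As $\cA\leq A$, this plane contains $u$. Since $T_e$ is horizontal, $\lim F_e$ is not horizontal. So the range of $x_3$ on each long neck $e$ is an interval of length comparable to $\ell_e$.

Fix a small $\delta>0$. Remove from $M$ the parts $|z|,|w|<\delta$ of the long necks and the parts $|z|<\delta$ of the ends. What remains has a bounded number of components, each with image of bounded diameter. Given a long neck $e$, its range of heights therefore contains an interval $I$, of length at least $c\ell_e$, over which $M$ consists only of pieces of the removed annuli. Here $c>0$ is constant along the sequence. Each piece crosses the whole slab over $I$. By \eqref{eq:end} and \eqref{eq:neck}, it stays at bounded distance from a flat cylinder spanned by its period $T'$ and its upward flux $F'$. The vectors $F'$ are bounded, and their vertical components $F'_3$ are bounded below by a positive constant.

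The lifts of these pieces to $\RR^3$ are disjoint. Their periods $T'$ are therefore all parallel to $T_e$, since otherwise two level curves would cross. Let $y$ be a horizontal linear coordinate orthogonal to $T_e$. Each lift separates the slab and stays at bounded distance from a plane $y=m'x_3+{\rm const}$. Translation by $\Lambda$ changes the constant by the multiples of a fixed nonzero number. Suppose that two pieces have slopes $m'$ and $m''$. If $|m'-m''|\,|I|$ were larger than a suitable constant, some lift of the first would pass from one side of a lift of the second to the other side. Hence
$$|m'-m''|=O(1/\ell_e).$$
Moreover $F'\cdot T_e=O(1/\ell_e)$ for every piece. For an end this product is zero. For a neck $e'$ it is $O(t_{e'})$ by \eqref{eq:null}, and $\ell_{e'}$ is at least a constant times $\ell_e$ because the neck crosses the slab.

It follows that the vectors $F'/F'_3$ all agree up to $O(1/\ell_e)$. The sum of the $F'$ is the flux through a level set, which is a multiple of $u$. So each $F'/F'_3$ equals $u/u_3+O(1/\ell_e)$. Taking $F'=\pm F_e$ proves the claim.
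\end{proof}

\subsection{Proof of Proposition \ref{algebraic}}
Here definable means definable in the structure $\RR_{\rm an,exp}$, which is o-minimal \cite{DM}. A definable set has finitely many connected components, each of them definable, and their number is bounded in any definable family. We also use the definable Chow theorem.

\begin{fact}[{\cite[Corollary 4.5]{PS}}]\label{chow}
A closed complex analytic subset of a complex quasi-projective variety is algebraic if it is definable.
\end{fact}

By Lemma \ref{compact}, finitely many charts cover $\Sigma$. In each chart the basic integrals \eqref{eq:basic} are definable functions. Let $\Sigma'\subset\cW$ be the set of points of these charts at which the real parts of the basic integrals take one of the finitely many lists of values given by Lemma \ref{bounded}. Then $\Sigma'$ is definable, and
$$\Sigma\cap\cW_\rho\subset\Sigma'\cap\cW_\rho\subset\cS_\rho .$$
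By Lemma \ref{openclosed} and Corollary \ref{analytic}, $\Sigma\cap\cW_\rho$ is open and closed in $\cS_\rho$. It is thus a union of connected components of $\Sigma'\cap\cW_\rho$. So it is definable, and its number of components is bounded independently of $\rho$. It is also a closed complex analytic subset of $\cW_\rho$, by Corollary \ref{analytic}. Fact \ref{chow} concludes the proof. \qed

\section{Proof of the finiteness theorems}\label{secfin}

\begin{prop}\label{nocurve}
The algebraic set $\Sigma\cap\cW_\rho$ is finite.
\end{prop}

\subsection{Algebraic families of embedded surfaces}
Suppose that the proposition fails. Then there is a nonconstant morphism from a smooth irreducible curve $C$ to $\Sigma\cap\cW_\rho$. Let $\overline C$ be the smooth completion of $C$. Since $\overline B$ is projective and $\Sigma$ is bounded in $E$, the morphism extends to $\overline C\to E$. We obtain a family $\cX\to\overline C$ of stable pointed curves, whose total space is a normal projective surface, and a section
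$$\Phi\in H^0(\cX,L)^{\oplus3}$$
with no zeros over $C$. Write $M_t$ for the embedded surface given by $t\in C$. By Corollary \ref{analytic}, the integral of $\Phi$ over any cycle of $M_t$ is locally constant in $t$.

\begin{lem}\label{curvature}
The Gaussian curvature $K$ of $M_t$ is uniformly bounded as $t$ tends to a point $t_0\in\overline C\setminus C$.
\end{lem}

\begin{proof}
On each $M_t$ the curvature tends to zero at the ends, so $|K|$ attains its maximum. Suppose that these maxima $\lambda_n^2$ tend to infinity for a sequence $t_n\to t_0$. Dilate $M_{t_n}$ by $\lambda_n$ about a point where the maximum is attained. A subsequence converges smoothly, as pointed immersions, to a complete non-flat minimal surface $S$ in $\RR^3$. The total curvature of $M_t$ is independent of $t$. So $S$ has finite total curvature, and in particular it is proper.

As in Lemma \ref{openclosed}, $S$ has no transverse self-intersection, and so it is a finite covering of an embedded surface of finite total curvature. The ends of that surface are parallel, and each is planar or catenoidal. At least one is catenoidal, since a proper non-flat minimal surface does not lie in a half-space \cite{HM}. Thus $S$ has an end, conformally a punctured disc, whose core curve has nonzero flux.

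Consequently, for any $\mu$ and all large $n$, the surface $M_{t_n}$ contains an annulus of modulus at least $\mu$ whose core curve $\gamma_n$ satisfies
$$F(\gamma_n)\neq0,\qquad F(\gamma_n)\to0 .$$
In particular $\gamma_n$ is homotopically nontrivial. In the complete hyperbolic metric of $M_{t_n}$, it is homotopic to a curve of length at most $\pi/\mu$. For $t$ near $t_0$, the lengths of the simple closed geodesics other than the core curves of the necks are bounded below by a positive constant. If $\mu$ is large, $\gamma_n$ is therefore homotopic, up to orientation, to a loop around a puncture or to the core curve of a neck. These classes are single-valued on a punctured neighborhood of $t_0$, so their fluxes are constant there. Hence $F(\gamma_n)$ takes finitely many values, which is a contradiction.
\end{proof}

\begin{lem}\label{gauss}
The Gauss maps of the surfaces $M_t$ extend to a morphism $\cG\colon\cX\to Q$.
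\end{lem}

\begin{proof}
We need only consider a point $y\in\cX$, lying over some $t_0\notin C$, at which $\Phi$ vanishes. It is not a marked point, because the residues $\rho_j$ are constant and nonzero.

We claim that $y$ has neighborhoods $U$ such that $U\cap M_t$ is connected and of arbitrarily small intrinsic diameter for $t$ near $t_0$. This is clear if $y$ is a smooth point of its fiber. Suppose that $y$ is a node $e$. Then $\rho_e$ is constant in $t$ and vanishes at $t_0$, so it is zero. By \eqref{eq:neckform}, $\Phi=f(z)\,dz-h(w)\,dw$ with $f$ and $h$ bounded. Hence the annulus $|z|,|w|<\delta$ has diameter $O(\delta)$, as claimed.

By Lemma \ref{curvature}, the sets $\cG(U\cap M_t)$ then have small diameter. Take a local section of $\cX\to\overline C$ through a point of $U$ which is smooth in the fiber over $t_0$. Along this section $\cG=[\Phi]$ has a limit as $t\to t_0$, since $\Phi$ is holomorphic in $t$. After shrinking $U$ in the direction of $t$, the map $\cG$ therefore sends the part of $U$ over $C$ into a small disc of $Q$. As $\cX$ is normal, $\cG$ extends by Riemann's extension theorem.
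\end{proof}

\begin{proof}[Proof of Proposition \ref{nocurve}]
By Lemma \ref{gauss}, $\Phi$ is the product of the pullbacks of the homogeneous coordinates by a section of $L\otimes\cG^*\mathcal O(-1)$. So
$$L=\cG^*\mathcal O(1)\otimes\mathcal O(D),$$
where $D$ is an effective Cartier divisor contained in the fibers over $\overline C\setminus C$. In a fiber coordinate at a smooth unmarked point, Lemma \ref{curvature} gives an inequality $|d\cG|\leq {\rm const}\cdot|\Phi|$, which passes to the limit on these fibers. Thus $\cG$ is constant on every component of $D$, and $\cG^*\mathcal O(1)\cdot D=0$. A divisor contained in fibers has nonpositive self-intersection, so
$$L\cdot D=D^2\leq0 .$$
By stability, $L$ has positive degree on every component of every fiber. It follows that $D=0$. Hence $L=\cG^*\mathcal O(1)$, and $L^2=0$ because $Q$ is a curve.

The number $L^2$ is by definition the degree on $\overline C$ of the class $\kappa_1$, and $\kappa_1$ is ample on $\overline M_{g,r}$ by a theorem of Cornalba \cite{Co} (see also \cite[Chapter XIV]{ACG}). So the moduli map is constant on $\overline C$. As $\overline B\to\overline M_{g,r}$ is finite, $\overline C$ maps to a single fiber of $E$. That fiber is an affine space, so the map is constant, contrary to our assumption.
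\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thmA}]
After a similarity we may assume that $\Lambda=\ZZ e_3$. By Proposition \ref{nocurve}, each $\Sigma_\rho$ is finite. Its cardinality is then its number of connected components, which is bounded in terms of $g$ and $r$ by Proposition \ref{algebraic}. A list of directions corresponds to at most $2^r$ values of $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The finiteness statement is Proposition \ref{nocurve}. As $\cA$ is locally constant by Corollary \ref{analytic}, every point of $\Sigma_\rho$ is isolated.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
In a smooth family the lattice and the Weierstrass data depend smoothly on the parameters. We normalize the surfaces locally by similarities, and check that the pairs $(\Lambda,\rho)$ then lie in a semialgebraic set of at most the stated dimension.

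In rank one take $\Lambda=\ZZ e_3$ and $F_1=e_1$. The periods $T_j$ are locally constant, and the $F_j$ are horizontal unit vectors with sum zero. The map $(F_2,\dots,F_r)\mapsto\sum F_j$ is a submersion outside the finitely many collinear configurations. So its zero set has dimension at most $r-3$. Here $r\geq4$, since $r$ is even and the lift of a surface with two opposite ends would lie in a slab.

In rank two take $\Lambda=\ZZ+\ZZ\tau$ in the horizontal complex plane, which accounts for two parameters. The coordinates of $T^+$ and $T^-$ in the basis $1,\tau$ are locally constant. If these two vectors are parallel, then $\rho$ is determined by $\tau$ and by the unit vector $u$ orthogonal to $T^+$. This gives three parameters. If they are not parallel, then $u$ is vertical, and \eqref{eq:balance} imposes the nontrivial equation $n^+|T^+|=n^-|T^-|$ on $\tau$. This leaves one parameter.

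If a family had more parameters, the constant rank theorem would give an arc in it along which $(\Lambda,\rho)$ is constant. By Theorems \ref{thmA} and \ref{thmB}, this arc meets only countably many translation classes of surfaces. Its members could not be pairwise non-similar.
\end{proof}

\begin{rem}
Theorem \ref{flux} and its proof are valid in $\RR^n/\Lambda$ for every $n$, but finiteness fails in higher codimension. General algebraic curves in $(\CC^*)^2\cong\RR^4/\ZZ^2$ with a fixed Newton polygon are embedded minimal surfaces whose ends have fixed periods and directions. When the polygon is two-dimensional and contains more than three lattice points, they move in nontrivial families. In agreement with Theorem \ref{flux}, all their complex periods are locally constant.
\end{rem}

\end{document}
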